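# Finite-time blowup for the two-dimensional Oldroyd-B and viscous non-resistive MHD equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct unforced, finite-energy solutions of the viscous Oldroyd-B and viscous non-resistive MHD equations on $\mathbb R^2$ whose stress and velocity gradient blow up like $(T-t)^{-1}$. For MHD, and for Oldroyd-B without relaxation, the data lie in the Hölder class of local well-posedness. The Oldroyd-B data also lie in $H^s$ for some $s>1$. For Oldroyd-B with arbitrary relaxation time, we obtain blowup from a conformation tensor that is uniformly close to the identity and $C^1$ away from one point. In every case the strong solution is unique up to the blowup time.

## 1. Introduction

On $\mathbb R^2$, with $(\nabla v)_{ij}=\partial_jv_i$ and $\operatorname{div}v=0$, consider

$$
\begin{aligned}
&\partial_tv+v\cdot\nabla v+\nabla p=\nu_0\Delta v+\mu_1\operatorname{div}\tau,\\
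&\partial_t\tau+v\cdot\nabla\tau+a_0\tau=\nabla v\,\tau+\tau\nabla v^{T}+\mu_2D(v),
\end{aligned}\tag{OB}
$$

and

$$
\begin{aligned}
&\partial_tv+v\cdot\nabla v+\nabla p=\nu_0\Delta v+\operatorname{div}(H\otimes H),\\
&\partial_tH+v\cdot\nabla H=H\cdot\nabla v,\qquad \operatorname{div}H=0 .
\end{aligned}\tag{MHD}
$$

Here $\nu_0,\mu_1,\mu_2>0$, $a_0\ge0$, and $D(v)$ is the symmetric part of $\nabla v$. The conformation tensor of (OB) is $A=I+2\tau/\mu_2$. For (MHD) we write $\tau=H\otimes H$.

### Previous results

Local existence for (OB) goes back to Guillopé and Saut [1]. Chemin and Masmoudi [2] proved local well-posedness in $H^s(\mathbb R^2)$ for $s>1$. They showed that blowup at time $T$ forces $\int_0^T(\|\tau\|_\infty+\|\tau\|_2^2)\,dt=\infty$. Lei, Masmoudi and Zhou [3] replaced $L^\infty$ by BMO. They worked with the $C^{1,\alpha}\times C^\alpha$ norms, for (OB) with $a_0=0$ and for (MHD). Local well-posedness of both systems in Hölder classes is due to Constantin and to Constantin and La [4]. See [5] for the Sobolev theory of (MHD), and [6] for a recent continuation criterion.

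Global regularity is known near equilibrium [2, 7], near a nonzero constant magnetic field [8], and with stress diffusion [9]. Global weak solutions are known for the corotational model [10].

In the negative direction, the following are known:

- norm inflation at low regularity [11];
- explicit singular solutions of infinite energy [12];
- blowup for a one-dimensional MHD model [13];
- instantaneous blowup of non-unique weak solutions of resistive MHD [14].

To my knowledge, it was open for both systems whether a finite-energy strong solution can blow up at all. We show that it can. Since the two-dimensional Navier–Stokes equations are globally regular, the singularity is caused by the elastic or magnetic stress.

### Results

A *strong solution* on $[0,T)$ is a distributional solution such that, on every $[0,T']$ with $T'<T$,

$$v\in L^\infty_t(L^2\cap L^\infty)\cap L^2_tH^1,\qquad \nabla v\in L^1_tL^\infty,\qquad \tau\ (\text{or }H)\in L^\infty_t(L^2\cap L^\infty).$$

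We say that data *blow up at time $T$* if they have a unique strong solution on $[0,T)$ and, for $t$ near $T$,

$$\frac c{T-t}\le\|\nabla v(t)\|_\infty\le\frac C{T-t},\qquad \frac c{T-t}\le\|\tau(t)\|_\infty\le\frac C{T-t}.\tag{1.1}$$

**Theorem 1 (MHD).** There is $\alpha>0$ such that, for all $\nu_0,T>0$, there are divergence-free data $v_0\in L^2\cap C^{1,\alpha}$ and $H_0\in C^\alpha_c$ that blow up at time $T$. The solution belongs to $L^\infty_{\rm loc}([0,T);C^{1,\alpha}\times C^\alpha)$. By taking $T$ large, the data can be made arbitrarily small in $(L^2\cap C^{1,\alpha})\times(L^2\cap C^\alpha)$.

**Theorem 2 (Oldroyd-B, Hölder and Sobolev data).** There are $\alpha,c_0>0$ and $s>1$ with the following property. If $a_0=0$ and $0<T\mu_1\mu_2/\nu_0\le c_0$, there are data $v_0\in H^{s+1}\cap C^{1,\alpha}$ and $\tau_0\in H^s\cap C_c^\alpha$ that blow up at time $T$. The tensor $A_0(x)$ is positive definite for every $x\ne0$, and $A_0(0)=0$. The solution belongs to $L^\infty_{\rm loc}([0,T);C^{1,\alpha}\times C^\alpha)$.

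**Theorem 3 (Oldroyd-B, uniformly positive data).** There is $c_0>0$ with the following property. Let $a_0\ge0$, $0<T(a_0+\mu_1\mu_2/\nu_0)\le c_0$ and $0<\varepsilon_0\le\frac12$. Then there are data with
$$\|A_0-I\|_{L^\infty}\le\varepsilon_0$$
that blow up at time $T$. The stress $\tau_0$ is compactly supported and $C^1$ on $\mathbb R^2\setminus\{0\}$. For some $q>2$ and $\alpha>0$, we have $\partial_2\tau_0\in L^q$ and $v\in L^\infty_{\rm loc}([0,T);L^2\cap C^{1,\alpha})$.

In all three theorems $\|\tau(t)\|_2$ stays bounded up to time $T$. So, by (1.1), in the Hölder class the $L^1$ time integrability in the criteria of [2, 3] cannot be weakened to weak-$L^1$.

**What is not proved.** The exponent $\alpha$ is small, and the problem for $C^\infty$ data remains open. The data of Theorem 2 degenerate at one point. The stress in Theorem 3 is not claimed to be continuous at that point.

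### Idea of the proof

Normalize $T=1$. We place pieces of stress at the scales $2^{-n}$ around a hyperbolic stagnation point. The $n$-th piece is stretched by the larger ones. It becomes active when $1-t\approx s_n\sim e^{-\eta n}$, and then adds to the strain felt by the smaller ones. Each piece contributes a total strain of order $\eta\ll1$, so at every scale the flow is almost linear.

We choose the shapes of the pieces so that the strain rate at the origin is approximately $\kappa/(1-t)$, for a prescribed $\kappa$. The $n$-th piece needs final amplitude $\eta/s_n$ and is amplified by the factor $s_n^{-2\kappa}$. Its initial amplitude is therefore $\eta s_n^{2\kappa-1}$.

The choice $\kappa=2$ gives Hölder data. The choice $\kappa=\frac12$ keeps a uniformly positive ambient stress under control. For MHD, each piece is realized by a finely folded magnetic field. The shapes are prescribed at the blowup time and the directions at the initial time, and the solution is found as a fixed point.

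The almost linear hyperbolic flow generated by outer scales comes from Kiselev and Šverák [15]. The use of a small Hölder exponent to make it dominant comes from Elgindi [16]. Infinitely many separated pieces were used for the Euler equations by Córdoba, Martínez-Zoroa and Zheng [17]. Estimate (3.2) is of the type used in Chemin's theory of striated regularity [18]. The uniqueness proof is Lagrangian, as in [4].

## 2. A class of velocity fields

### Normalization and parameters

Write the physical unknowns as
$$\tfrac LT\,u(x/L,t/T),\qquad \tfrac{\nu_0}{\mu_1T}\,\tau(x/L,t/T),\qquad (\nu_0/T)^{1/2}H(x/L,t/T).$$
The equations on $0\le t<1$ become

$$
\begin{aligned}
&\partial_tu+u\cdot\nabla u+\nabla p=\nu(\Delta u+\operatorname{div}\tau),\\
&\partial_t\tau+u\cdot\nabla\tau+a\tau=\nabla u\,\tau+\tau\nabla u^T+2\mu D(u),
\end{aligned}\tag{2.1}
$$

where $\nu=\nu_0T/L^2$, $a=a_0T$ and $\mu=\mu_1\mu_2T/(2\nu_0)$. For MHD, $a=\mu=0$. Since $L$ is free, so is $\nu$.

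Fix $\beta=1/100$. We choose, in this order, $\delta$ small, $M$ large, $\eta$ small and $\nu$ large. Put $\epsilon=\eta^{1/2}$ and $\omega_*=\eta\delta^2$.

In Sections 2–5, the constants in $C$, $O(\cdot)$ and $\asymp$ are absolute, and those in $C_\delta$ and $O_\delta(\cdot)$ depend only on $\delta$. We take $\eta$ so small that $M\eta\le\epsilon$, and $C_\delta\epsilon\le\delta$ for each of the finitely many constants $C_\delta$ below. Any smaller $\eta$ also works.

The three theorems correspond to three cases.

- **Case I:** $\kappa=2$ and $a=\mu=0$.
- **Case II:** $\kappa=2$, $a=0$ and $0<\mu\le\delta\omega_*$.
- **Case III:** $\kappa=\frac12$, $0\le a\le\delta$ and $0<\mu\le\delta/M$. These conditions do not involve $\eta$.

For $n\ge0$ and $t\in[0,1]$, define

$$s_n=\delta^{-2}e^{-\eta n},\qquad \theta_n=\frac{s_n}{s_n+1-t},\qquad S_n^*=\frac{\kappa}{s_n+1-t},$$
$$W_n=2^{-n}\theta_n^{-\kappa},\qquad \omega_n=\frac\eta{s_n}\theta_n^{7/4}.$$

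Here $W_n$ is the $n$-th length scale, $S^*_n$ is the intended strain rate at that scale, and $\omega_n$ is the size of the errors. We have $S_n^*=\kappa\dot\theta_n/\theta_n$ and $\omega_n\,dt=\eta\theta_n^{-1/4}d\theta_n$. Also

$$\theta_n\ge\tfrac12e^{-\eta n},\qquad \tfrac32\le W_n/W_{n+1}\le2,\qquad e^{-\eta}\le\omega_{n+1}/\omega_n\le e^\eta.\tag{2.2}$$

For $n\ge1$,

$$d_n^*:=S_n^*-S_{n-1}^*=\frac{\kappa\eta}{s_n}\theta_n^2\,(1+O(\eta)),\qquad \int_0^1\omega_n\le C\int_0^1d_n^*\le C\eta.\tag{2.3}$$

Finally,

$$\sum_{j\le n}\omega_j\le CS_n^*,\qquad \sum_{j\ge0}\min\Big(\int_0^t\omega_j,\int_t^1\omega_j\Big)\le C.\tag{2.4}$$

To see (2.4), split the sums at $s_j=1-t$. Both halves are bounded by geometric series with ratio $e^{-c\eta}$. For the second sum, use $\int_0^t\omega_j\le C\eta(s_j/(1-t))^{3/4}$ and $\int_t^1\omega_j\le\eta(1-t)/s_j$.

### The class

Write $[f]_{\beta;E}$ for the Hölder seminorm on $E$, omitting $E$ when it is $\mathbb R^2$. Put $J=\operatorname{diag}(1,-1)$ and $\nabla^\perp=(\partial_2,-\partial_1)$.

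Call $u$ *symmetric* if it commutes with both coordinate reflections. For such $u$, the matrix $\nabla u$ is diagonal on the axes. Set
$$S_n(t)=\partial_1u_1\big((0,W_n(t)),t\big).$$

Let $\mathcal K$ be the set of continuous symmetric vector fields on $\mathbb R^2\times[0,1]$ that are $C^1$ in $x$ and divergence-free for $x\neq0$, and that satisfy, for all $n\ge0$ and all $t$:

- **(K1)** $[\nabla u(t)]_{\beta;\,|x|\ge W_n}\le M\omega_nW_n^{-\beta}$.
- **(K2)** $\sup_{|x|\ge W_0}|\nabla u|\le M\omega_*$, $\ \|\nabla u\|_{L^2_{t,x}}\le M\omega_*$, and $\|u\|_{L^\infty_{t,x}}\le\nu^{1/100}$.
- **(K3)** $|S_n-S_n^*+S_0^*|\le\frac14S_n^*$ and $\big|\int_0^t(S_n-S_n^*)\big|\le1$.

Give $\mathcal K$ the topology of locally uniform convergence. By (K1) and interpolation, $\nabla u$ is continuous for $x\ne0$, and convergence in $\mathcal K$ implies locally uniform convergence of the gradients there. The set $\mathcal K$ is closed and convex.

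Let $u\in\mathcal K$. For all $n\ge0$ and $r>0$,

$$[\nabla u]_{\beta;\,|x|\ge r}\le CM\omega_nW_n^{-\beta}\max(1,W_n/r)^{2\beta}.\tag{2.5}$$

Indeed, if $r<W_n$, apply (K1) at an index $m$ with $W_m\le r<2W_m$. By (2.2), $\omega_m\le(W_n/W_m)^\beta\omega_n$, which gives (2.5).

Comparing $x$ with $(0,W_n)$ gives

$$|\nabla u-S_nJ|+\Big|\frac{u_1}{x_1}-S_n\Big|+\Big|\frac{u_2}{x_2}+S_n\Big|\le CM\omega_n\max\Big(\frac{|x|}{W_n},\frac{W_n}{|x|}\Big)^{2\beta}.\tag{2.6}$$

For the quotients we used $u_1/x_1=\int_0^1\partial_1u_1(\vartheta x_1,x_2)\,d\vartheta$, its analogue for $u_2$, and the integrability of $\vartheta^{-2\beta}$. In particular,

$$|\nabla u|+|u|/|x|\le CM\omega_*(1+|x|^{-2\beta}),\qquad\|\nabla u(t)\|_\infty\le C/(1-t).\tag{2.7}$$

Put $\lambda_n(t_1,t_2)=\exp\int_{t_1}^{t_2}S_n$. By (K3), $|S_n|\le\frac54S_n^*$ and

$$e^{-2}\le\lambda_n(t_1,t_2)\Big(\frac{\theta_n(t_1)}{\theta_n(t_2)}\Big)^{\kappa}\le e^2,\qquad S_n\ge\tfrac12S_n^*\ \text{ if }s_n\le1/\delta.\tag{2.8}$$

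### The flow

Let $X_{t,t'}(x)$ be the position at time $t'$ of the particle that is at $x$ at time $t$. Put

$$\mathcal A_n(t)=\{W_n(t)/50\le|x|\le50W_n(t)\},\qquad\epsilon_n(t)=\frac{M\eta\,\theta_n(t)^{3/4}}{1+s_n}\le\epsilon.$$

**Lemma 1.** Let $t\le1$ and $x\in\mathcal A_n(t)$.

(a) For $0\le t'\le t$,
$$X_{t,t'}(x)=\big(\lambda_n(t',t)^{-1}x_1e^{O(\epsilon)},\ \lambda_n(t',t)\,x_2e^{O(\epsilon)}\big).$$
Along this trajectory, $E=\nabla u-S_nJ$ satisfies $\int_0^t|E|\le C\epsilon_n(t)$.

(b) For $t_1\le t_2\le t$, let $F(t_1,t_2;x)$ be the derivative of $X_{t_1,t_2}$ at the point $X_{t,t_1}(x)$. With $\lambda=\lambda_n(t_1,t_2)$,
$$|F-\operatorname{diag}(\lambda,\lambda^{-1})|+W_n(t)^\beta[F(t_1,t_2;\cdot)]_{\beta;\mathcal A_n(t)}\le C\lambda\,\epsilon_n(t).$$

*Proof.* Let $Q(t')=\theta_n(t)/\theta_n(t')\ge1$, so that $W_n(t')=Q^\kappa W_n(t)$. We have

$$M\int_0^t\omega_nQ^{1/4}\,dt'\le C\epsilon_n(t).\tag{2.9}$$

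For $s_n\le1$, this follows by using $\theta_n$ as the variable of integration. For $s_n\ge1$, use $\theta_n\ge\frac12$ and $\omega_n\le\eta/s_n$.

Follow the trajectory backward for as long as the formula in (a) holds with factors in $[\frac12,2]$ in place of $e^{O(\epsilon)}$. During this time, $cQ^{-2\kappa}\le|X|/W_n(t')\le C$. Since $4\kappa\beta<\frac14$, the left side of (2.6) is at most $CM\omega_nQ^{1/4}$ along the trajectory. Integrating $\frac d{dt'}\log|X_i|=u_i/X_i$ and using (2.9) improves the factors to $e^{O(\epsilon)}$. A coordinate that vanishes remains zero. This proves (a) by continuity.

The matrix $F$ is the propagator of $\dot\xi=(S_nJ+E)\xi$. By (2.8), the propagator of $S_nJ$ has norm at most $C\lambda_n$. Duhamel's formula and Gronwall's inequality give the first bound in (b).

Since $\det F=1$, we have $|F^{-1}|=|F|$. Any two points $x,\tilde x$ of the annulus are joined within it by a path of length at most $C|x-\tilde x|$. Their trajectories therefore satisfy
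$$|X-\tilde X|/W_n(t')\le C|x-\tilde x|/W_n(t).$$
By (2.5), $|E-\tilde E|\le CM\omega_nQ^{1/4}(|x-\tilde x|/W_n(t))^\beta$. Insert this in
$$F(t_1,t_2;x)-F(t_1,t_2;\tilde x)=\int_{t_1}^{t_2}F(t',t_2;x)(E-\tilde E)F(t_1,t';\tilde x)\,dt'$$
and use (2.9). ∎

We abbreviate $F_{t',t}(x)=F(t',t;x)=(\nabla X_{t,t'}(x))^{-1}$.

## 3. The Stokes operator

Let $\mathbb P$ be the Leray projection, and let $(\operatorname{div}f)_i=\partial_jf_{ij}$. The velocity gradient that a stress $f$ produces in steady Stokes flow is
$$\mathcal Rf=\nabla(-\Delta)^{-1}\mathbb P\operatorname{div}f.$$
This is a Fourier multiplier of degree zero, and $\mathcal R(\rho I)=0$ for every scalar function $\rho$.

Let $\|g\|_*=\sup_{r>0}r^{1-\beta}\|\varphi_r*g\|_\infty$ be the $\dot B^{\beta-1}_{\infty,\infty}$ norm, where $\varphi_r=r^{-2}\varphi(\cdot/r)$ is a Littlewood–Paley kernel. The standard multiplier estimates [18, Chapter 2] give, for $f\in L^2$,

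$$[\mathcal Rf]_\beta+[\Delta^{-1}\operatorname{div}\operatorname{div}f]_\beta\le C\|\operatorname{div}f\|_*\le C[f]_\beta.\tag{3.1}$$

For a scalar $g$ and a vector field $w$,

$$\|\operatorname{div}(gw)\|_*\le C[g]_\beta\|w\|_\infty+\|g\|_\infty\|\operatorname{div}w\|_*.\tag{3.2}$$

This follows by writing $g(y)=(g(y)-g(x))+g(x)$ in $\int\nabla\varphi_r(x-y)\cdot w(y)g(y)\,dy$.

If $g$ is supported in a strip $|x_1|\le d$, then $|\varphi_r*g|\le C\min(1,d/r)\|g\|_\infty$. Hence

$$\|g\|_*\le Cd^{1-\beta}\|g\|_\infty.\tag{3.3}$$

Fix $t$. For $n\ge1$, an *$n$-piece of size $m$* is a bounded matrix field $f$, supported in $|x|\le50W_n$, such that
$$W_n^{-2}\|f\|_1+W_n^\beta\|\operatorname{div}f\|_*\le m\omega_n.$$
A *$0$-piece of size $m$* is a matrix field with $\|f\|_2+[f]_\beta\le m\omega_*$.

**Lemma 2.** Let $f_n$ be an $n$-piece of size $m$ for each $n\ge0$. Then $\mathcal G=\sum_n\mathcal Rf_n$ satisfies

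$$[\mathcal G]_{\beta;\,|x|\ge W_n}\le Cm\omega_nW_n^{-\beta},\qquad\sup_{|x|\ge W_0}|\mathcal G|\le Cm\omega_*,$$
$$\Big|\mathcal G(0,W_n)-\sum_{j=1}^n\mathcal Rf_j(0)\Big|\le Cm(\omega_n+\omega_*).$$

The same holds with $\Delta^{-1}\operatorname{div}\operatorname{div}$ in place of $\mathcal R$.

*Proof.* Let $\mathcal G_j=\mathcal Rf_j$. By (3.1), $[\mathcal G_j]_\beta\le Cm\omega_jW_j^{-\beta}$. For $j\ge1$ and $|x|\ge100W_j$, the kernel bounds give
$$|\mathcal G_j|+|x||\nabla\mathcal G_j|\le Cm\omega_j(W_j/|x|)^2.$$
Together these imply $\|\mathcal G_j\|_\infty\le Cm\omega_j$. For $j=0$, the same bound follows from the $L^2$ and Hölder bounds.

For $j>n$, it follows that the supremum of $\mathcal G_j$ on $|x|\ge W_n$, and $W_n^\beta$ times its seminorm there, are at most $Cm\omega_j(W_j/W_n)^2$. For $j\le n$, both $W_n^\beta[\mathcal G_j]_\beta$ and $|\mathcal G_j(0,W_n)-\mathcal G_j(0)|$ are at most $Cm\omega_j(W_n/W_j)^\beta$. By (2.2), each family of bounds sums to at most $Cm\omega_n$. ∎

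Fix a smooth radial cutoff $\Theta$ that equals $1$ for $|x|\le1$ and $0$ for $|x|\ge2$. Put $\Theta_n=\Theta(\cdot/W_n)$.

**The set $\mathcal K$ is nonempty.** Let $u^{(n)}=d_n^*\nabla^\perp(x_1x_2\Theta_n)$. Then $-\nabla u^{(n)}$ is an $n$-piece of size $C$. Moreover $\mathcal R(-\nabla u^{(n)})=\nabla u^{(n)}$ and $\nabla u^{(n)}(0)=d_n^*J$. By Lemma 2 and the bound $\sum\omega_nW_n\le C\omega_*$, the field $\sum_{n\ge1}u^{(n)}$ belongs to $\mathcal K$.

### Prescribing the strain

If $f$ vanishes near $0$, then $(\mathcal Rf)_{11}(0)=\int K:f$, where $K$ is smooth off the origin and homogeneous of degree $-2$. The $(1,1)$ entry of the Stokeslet is $\frac1{4\pi}(-\log|x|+x_1^2/|x|^2)$. Differentiating it twice in $x_1$ gives

$$K_{11}(x)=k(x):=\frac{x_1^4-6x_1^2x_2^2+x_2^4}{4\pi|x|^6}.$$

This function has mean zero on circles. Define

$$G[h](z)=\int k(zy_1,y_2)h(y)\,dy,\qquad\Gamma=\{1<|y|<\tfrac32,\ |y_1|<|y_2|\},$$
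$$z_n(t)=\lambda_n(t,1)^{-2}\asymp\theta_n(t)^{2\kappa}.$$

**Lemma 3.** For $n\ge1$ there are smooth functions $h_n$, even in each variable and depending continuously (in $C^2$) on $u\in\mathcal K$, with $\|h_n\|_{C^2}\le C_\delta$ and

$$|z_n^2\,G[h_n](z_n)-\theta_n^2|\le C\delta\,\theta_n^{7/4}\quad\text{for }0\le t\le1.\tag{3.4}$$

In Case III, $h_n$ is supported in $\Gamma$. In Cases I and II, $h_n=g_n^2$, where $g_n$ has the same smoothness, symmetry, continuity and bound. The function $g_n$ is supported in $0.9\le|y|\le1.6$, and $g_n\ge1$ on $1\le|y|\le\frac32$.

*Proof.* **Density.** The functions $G[h]$, with $h\in C_c^\infty(\Gamma)$ even in each variable, are dense in $C[0,1]$. Indeed, suppose a measure $m$ annihilates them. Then $\int k(zy_1,y_2)\,dm(z)=0$ for all $y\in\Gamma$. On $\Gamma$,

$$k(zy_1,y_2)=\frac1{4\pi y_2^2}\sum_{j\ge0}(-1)^j(2j+1)^2\Big(\frac{zy_1}{y_2}\Big)^{2j}.$$

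So all even moments of $m$ vanish, and $m=0$.

**Choice of $h$.** Suppose first that $s_n\le1/\delta$. By (2.8), $z_n$ increases to $1$ and $\dot z_n/z_n\asymp\dot\theta_n/\theta_n$. Define $f\in C[0,1]$ by
$$f(z_n(t))=z_n^{-2}\theta_n(\theta_n-\delta^4)_+,$$
extended by a constant on $[0,z_n(0)]$. Where $\theta_n\ge\delta^4$ we have $z_n\ge c\delta^{16}$. Thus $f$ lies in the compact set $\{\|f\|_{W^{1,\infty}}\le C_\delta\}$ of $C[0,1]$, and it depends continuously on $u$.

Cover this compact set by finitely many open $\delta$-balls centred at functions $G[h^{(i)}]$. Take a subordinate partition of unity $\pi_i$, and put $h=\sum_i\pi_i(f)h^{(i)}$. The left side of (3.4) is then at most
$$\delta z_n^2+\theta_n\min(\theta_n,\delta^4)\le C\delta\theta_n^{7/4}.$$

If $s_n>1/\delta$, then $\theta_n$ and $z_n$ are both $1+O(\delta)$. In this case take one fixed $h$ with $G[h](1)=1$. In Case III, set $h_n=h$.

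**Positivity.** Let $\chi$ be a smooth radial function supported in $0.9\le|y|\le1.6$ and equal to $1$ on $1\le|y|\le\frac32$. Then $G[\chi^2](z)=0$ for every $z>0$. To see this, put $x=(zy_1,y_2)$ and use polar coordinates in $x$. The radial integral, taken against $dr/r$, does not depend on the angle, and $k$ has mean zero.

In Cases I and II we may therefore take $g_n=\chi\sqrt{C_\delta+h}$ with $C_\delta$ large. Then $h_n=h+C_\delta\chi^2$ still satisfies (3.4). ∎

## 4. The stress associated with a velocity field

Fix $u\in\mathcal K$. We build a solution of the stress equation in (2.1) from an ambient part and a sequence of driving pieces.

### The ambient stress

In Case I, put $B=0$.

In Case II, fix a smooth radial function $\zeta$ with $\zeta(0)=0$, $\zeta>0$ elsewhere, and $\zeta=1$ for $|x|\ge1$. Put
$$B=\mu\big(\zeta(X_{t,0})F_{0,t}F_{0,t}^T-I\big).$$

In Case III, put
$$B=\mu\Big(e^{-at}F_{0,t}F_{0,t}^T+a\int_0^te^{-a(t-t')}F_{t',t}F_{t',t}^T\,dt'-I\Big).$$

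These solve the stress equation with initial data $\mu(\zeta-1)I$ and $0$, respectively.

**Lemma 4.** We have $B=\sum_{n\ge0}B_n$, where $B_n$ is an $n$-piece of size $C\delta$ and $\|B_n\|_\infty+W_n^\beta[B_n]_\beta\le C\delta\omega_n$.

*Proof.* We first show that

$$W_n^\beta[B]_{\beta;\mathcal A_n(t)}\le C\delta\omega_n.\tag{4.1}$$

In Case III, $\lambda_n(t',t)^2\le C\theta_n(t)(1+s_n)/s_n$, so $\lambda_n^2\epsilon_n\le CM\omega_n$. Now (4.1) follows from Lemma 1(b) and $\mu M\le\delta$.

In Case II, Lemma 1 gives $|X_{t,0}|+W_n(t)|\nabla X_{t,0}|\le CW_n(0)$ on $\mathcal A_n(t)$. Since $\zeta(0)=0$, on this annulus
$$|B+\mu I|+W_n^\beta[B]_{\beta;\mathcal A_n(t)}\le C\mu W_n(0)\theta_n(0)^{-4}\le C\mu2^{-n}e^{6\eta n}\le C\mu\,\omega_n/\omega_*.$$
This gives (4.1).

By (2.7), trajectories starting in $|x|\ge W_0$ stay in $|x|\ge\frac12$. There the $C^\beta$ norm of $\nabla u$ is at most $CM\omega_*$. Along these trajectories, $|F_{t',t}-I|\le C\int_0^1|\nabla u\circ X|$. Using (K2) and preservation of area, we find that $F_{t',t}-I$ has norm at most $CM\omega_*$ in $L^2\cap C^\beta(|x|\ge W_0)$. In both cases, $B$ therefore has norm at most $C\delta\omega_*$ in that space.

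Let $c_n=B(0,W_n)$. Put $B_0=(1-\Theta_0)B+\Theta_0c_0$ and, for $n\ge1$,
$$B_n=(\Theta_{n-1}-\Theta_n)(B-c_n)+\Theta_{n-1}(c_n-c_{n-1}).$$
The partial sums equal $(1-\Theta_n)B+\Theta_nc_n$, and the estimates above give the stated bounds. ∎

### The driving pieces

Fix $n\ge1$, and drop this index from $z,\theta,W,h,g$. Let $\Omega=\{\frac12\le|y|\le2\}$, and define

$$\Xi_t(y)=X_{1,t}(2^{-n}y)\quad(y\in\Omega),\qquad Y_t=\Xi_t^{-1},$$
$$\phi=\frac{(X_{t,0})_2}{\lambda_n(0,1)},\qquad b=\nabla^\perp\phi=\frac{F_{0,t}e_1}{\lambda_n(0,1)}.$$

The functions $Y$ and $\phi$ are transported by $u$, and $b$ solves the magnetic field equation. Lemma 1 with final time $1$ gives

$$
\begin{gathered}
\Xi_t(y)=2^{-n}\big(z^{1/2}y_1e^{O(\epsilon)},\,z^{-1/2}y_2e^{O(\epsilon)}\big),\qquad|\Xi_t|\le20W,\\
\|z^{-1/2}\,b\circ\Xi-e_1\|_{C^\beta(\Omega)}\le C\epsilon,\qquad\|(\nabla Y)\circ\Xi\|_{C^\beta(\Omega)}\le C2^nz^{-1/2}.
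\end{gathered}\tag{4.2}
$$

In Cases II and III, put
$$\Sigma_n=e^{-at}h(Y)\,b\otimes b.$$
In Case I, put
$$\Sigma_n=V_n\otimes V_n,\qquad V_n=\frac{\sqrt2}N\nabla^\perp\big(g(Y)\sin N\phi\big),\qquad N=2^n\Lambda,\quad\Lambda=2^n/\eta.$$

These fields are extended by zero. Each $\Sigma_n$ solves the stress equation without the term $2\mu D(u)$, and respects the reflection symmetries. Each $V_n$ is divergence-free and solves the magnetic field equation.

The supports for different $n$ are disjoint at time $1$, and hence at all times. The $n$-th support has area at most $C4^{-n}$.

**Lemma 5.** Let $\rho_n=(\Sigma_n)_{11}$ in Case III, and $\rho_n=0$ otherwise. Then:

1. $\|\Sigma_n\|_\infty\le C_\delta z$.
2. $\frac\eta{s_n}(\Sigma_n-\rho_nI)$ is an $n$-piece of size $C_\delta$.
3. $(\mathcal R\Sigma_n)_{11}(0)=\theta^2+O(\delta\theta^{7/4})$.

*Proof.* In Cases II and III, assertion 1 follows from (4.2). In Case I it is proved in Step 3. Assertion 1 implies $W^{-2}\|\Sigma_n\|_1\le C_\delta z^2\le C_\delta\theta^2$. So for assertion 2 it suffices to show

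$$W^\beta\|\operatorname{div}(\Sigma_n-\rho_nI)\|_*\le C_\delta\theta^{7/4}.\tag{4.3}$$

**Step 1: the strain at the origin.** Put $y_z=(z^{1/2}y_1,z^{-1/2}y_2)$. By (4.2),
$$4^{-n}K(\Xi(y))=K(y_z)+O(\epsilon|y_z|^{-2}).$$
Also $k(y_z)=z\,k(zy_1,y_2)$. Changing variables gives

$$\int K:h(Y)\,b\otimes b\,dx=z^2G[h](z)+O_\delta\Big(\epsilon z\int_{\operatorname{supp}h}|y_z|^{-2}dy\Big).$$

We have $\int_\Gamma|y_z|^{-2}\le Cz$. The polar coordinate argument of Lemma 3 gives $\int_\Omega|y_z|^{-2}=2\pi\log4$. So the error is $O_\delta(\epsilon z^2)$ in Case III and $O_\delta(\epsilon z)$ otherwise. In every case it is $O(\delta\theta^2)$. Together with (3.4) and $a\le\delta$, this proves assertion 3 in Cases II and III.

**Step 2: (4.3) in Case II.** If $f\circ\Xi$ is supported in the interior of $\Omega$, the bound on $\nabla Y$ gives

$$W^\beta[f]_\beta\le Cz^{-\beta}[f\circ\Xi]_{\beta;\Omega}.\tag{4.4}$$

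Hence $W^\beta[h(Y)b\otimes b]_\beta\le C_\delta z^{1-\beta}$. This suffices, because $z\asymp\theta^4$.

**Step 3: Case I.** The phase $N\phi\circ\Xi$ does not depend on $t$. By (4.2) at $t=1$, its gradient is $\Lambda(e_2+O(\epsilon))$. By (2.2), $z^{-2}\le C\Lambda^{1/4}$. Expanding,
$$V_n=\sqrt2\,g(Y)\cos(N\phi)\,b+\sqrt2N^{-1}\sin(N\phi)\,\nabla^\perp(g(Y)).$$
The two terms are bounded by $C_\delta z^{1/2}$ and $C_\delta\Lambda^{-1}z^{-1/2}$. Their $C^\beta$ norms in the variable $y$ obey the same bounds multiplied by $\Lambda^\beta$. This proves assertion 1. It also shows that

$$\Sigma_n=h(Y)\,b\otimes b+h(Y)\cos(2N\phi)\,b\otimes b+R,$$
$$\|R\circ\Xi\|_{C^\beta}\le C_\delta\Lambda^{\beta}(\Lambda^{-1}+\Lambda^{-2}z^{-1})\le C_\delta\epsilon z.$$

The first term was treated in Steps 1 and 2. The term $R$ obeys (4.3) by (4.4), and it contributes $O_\delta(\epsilon z)$ to the strain at the origin.

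The middle term equals $h(Y)\,b\otimes w$, where
$$w=(2N)^{-1}\nabla^\perp\big(\tilde\chi(Y)\sin2N\phi\big).$$
Here $\tilde\chi$ is a fixed cutoff, supported in the interior of $\Omega$ and equal to $1$ near $\operatorname{supp}h$. We have $\operatorname{div}w=0$ and $|w|\le Cz^{1/2}$. By (3.2) and (4.4), the middle term contributes at most $C_\delta z^{1-\beta}$ to (4.3).

As in Step 1, its contribution to the strain at the origin is
$$z\int k(y_z)h(y)\cos(2N\phi\circ\Xi)\,dy+O_\delta(\epsilon z).$$
Write the cosine as $(2\Lambda)^{-1}\partial_{y_2}\sin(2N\phi\circ\Xi)+O(\epsilon)$ and integrate by parts. Since $|\partial_{y_2}(k(y_z)h)|\le C_\delta z^{-2}$, the contribution is
$$O_\delta\big(z(\epsilon+\Lambda^{-1}z^{-2})\big)=O_\delta(\epsilon z).$$
This completes Case I.

**Step 4: (4.3) in Case III.** Now $z\asymp\theta$, and (4.4) is not enough. We use the thinness of the support. By (4.2), at every time $\Xi_t(\Gamma)$ lies in
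$$\mathcal A_n(t)\cap\{|x_1|\le d,\ |x_2|\ge W/20\},\qquad d=C\theta W.$$
Moreover $|\nabla Y|\le C/d$. We claim that, on $\Xi_t(\Gamma)$,

$$|\partial_2Y|\le C\theta^{3/4+\beta}/d.\tag{4.5}$$

We have $\partial_2Y=2^n\xi(1)$, where $\dot\xi=(S_nJ+E)\xi$ along the trajectory and $\xi(t)=e_2$. The derivative $\partial_2u_1$ vanishes on $x_1=0$. So (2.5) gives $|E_{12}|\le CM\omega_n\theta^\beta$ along the trajectory.

Put $\lambda(t')=\lambda_n(t,t')$ and $m=\sup_{t\le t'\le1}|\xi_1|/\lambda$. Recall that $\int|E|\le C\epsilon$. Solving the scalar equation for $\xi_2$ gives
$$|\xi_2|\le C\lambda^{-1}+C\epsilon m\lambda.$$
Solving the equation for $\xi_1$ then gives

$$m\le C\int_t^1|E_{12}|(\lambda^{-2}+\epsilon m)\,dt'\le CM\eta\,\theta\int_\theta^1\vartheta^{-5/4+\beta}d\vartheta+C\epsilon^2m,$$

where $\theta=\theta(t)$. Hence $m\le C\theta^{3/4+\beta}$ and $|\xi(1)|\le C\theta^{-1/2}\theta^{3/4+\beta}$. This is (4.5).

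Lemma 1(b), now with final time $t$, gives
$$|b_ib_j|\le C\theta,\qquad W^\beta[b_ib_j]_\beta\le C\theta^{7/4}\quad\text{on }\mathcal A_n(t).$$
Extend each $b_ib_j$ to the plane with the same bounds. We have

$$\Sigma_n-\rho_nI=e^{-at}h(Y)\begin{pmatrix}0&b_1b_2\\ b_1b_2&b_2^2-b_1^2\end{pmatrix}.$$

In the divergence, the second column is differentiated only in $x_2$. Apply (3.2) with $w=h(Y)e_2$, and then (3.3) and (4.5). This gives

$$\|\partial_2(h(Y)b_ib_j)\|_*\le C_\delta\big(\theta^{7/4}W^{-\beta}+\theta\cdot\theta^{3/4+\beta}d^{-\beta}\big)\le C_\delta\theta^{7/4}W^{-\beta}.$$

The first column contains only $h(Y)b_1b_2$. By symmetry, $b_2=0$ on $x_1=0$. Hence $|b_1b_2|\le[b_1b_2]_\beta d^\beta$ on the support of $h(Y)$. Since $[h(Y)]_\beta\le C_\delta d^{-\beta}$, we get
$$[h(Y)b_1b_2]_\beta\le C_\delta[b_1b_2]_\beta\le C_\delta\theta^{7/4}W^{-\beta}.$$
This proves (4.3). ∎

### Choice of amplitudes

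Define

$$\tau_n=\gamma_n\frac{\kappa\eta}{s_n}\Sigma_n,\qquad\tau[u]=B+\sum_{n\ge1}\tau_n,\qquad r_n(t)=\big(\mathcal R(B_n+\tau_n)\big)_{11}(0)-d_n^*.$$

The constant $\gamma_n$ is fixed by the condition $\int_0^1r_n=0$. This prevents errors in the total stretching from accumulating over infinitely many scales.

By (2.3) and Lemmas 4 and 5, the choice $\gamma_n=1$ would give $r_n=O(\delta\omega_n)$. The coefficient of $\gamma_n$ in $\int_0^1r_n$ is $(1+O(\delta))\int_0^1d_n^*$. So $\gamma_n$ is uniquely determined, and

$$\gamma_n=1+O(\delta),\qquad|r_n|\le C\delta\omega_n,\qquad\int_0^1r_n=0.\tag{4.6}$$

Since $\|\tau_n\|_q\le C_\delta\omega_*e^{\eta n}4^{-n/q}$, Lemma 4 gives

$$\sup_{t\le1}\|\tau[u](t)\|_q\le C_\delta\omega_*\le1\qquad(2\le q\le16).\tag{4.7}$$

The field $\tau[u]$ solves the stress equation in (2.1). In Case I, disjointness of the supports gives $\tau[u]=H\otimes H$, where
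$$H=\sum_nH_n,\qquad H_n=(\gamma_n\kappa\eta/s_n)^{1/2}V_n.$$
This $H$ is divergence-free and solves the magnetic field equation.

## 5. The fixed point

Write $\tau=\tau[u]$, and set $\tau(t)=\tau(0)$ for $-1\le t\le0$. For $0\le t\le1$, define

$$\tilde u(t)=\nu\int_{-1}^te^{\nu(t-t')\Delta}\mathbb P\operatorname{div}\tau\,dt'-\int_0^te^{\nu(t-t')\Delta}\mathbb P(u\cdot\nabla u)\,dt'.\tag{5.1}$$

The integral over $[-1,0]$ only selects the initial velocity,

$$\tilde u(0)=\int_0^\nu e^{r\Delta}\mathbb P\operatorname{div}\tau(0)\,dr.\tag{5.2}$$

If $\tilde u=u$, then $(u,\tau[u])$ solves (2.1).

**Proposition 6.** The map $u\mapsto\tilde u$ has a fixed point in $\mathcal K$.

*Proof.* **Inertia is negligible.** By (2.7) and (K2), $\|\nabla u\|_{L^q_{t,x}}\le C$ for $2\le q\le16$. By (4.7) and the stress equation, $\partial_t\tau=f_0+\operatorname{div}f_1$, where
$$\|f_0\|_{L^8_{t,x}}+\|f_1\|_{L^8_{t,x}}+\|u\cdot\nabla u\|_{L^8_{t,x}}\le C\nu^{1/100}.$$
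Integrating (5.1) by parts in time gives

$$\nabla\tilde u-\mathcal R\tau=-e^{\nu(t+1)\Delta}\mathcal R\tau(0)-\int_0^te^{\nu(t-t')\Delta}\big(\mathcal R\partial_t\tau+\nabla\mathbb P(u\cdot\nabla u)\big)dt'.$$

The operators $e^{r\Delta}$ and $\nabla e^{r\Delta}$ map $L^8$ to $C^\beta$ with norm at most $C(r^{-1/8}+r^{-2/3})$. The operators $\mathcal R$ and $\mathbb P$ are bounded on $L^8$. Hölder's inequality in time gives, for $\nu$ large,

$$\sup_t\|\nabla\tilde u-\mathcal R\tau\|_{C^\beta}\le C\nu^{1/100-1/8}\le\omega_*.\tag{5.3}$$

**Conditions (K1) and (K2).** The field $\tilde u$ is symmetric and divergence-free. By Lemmas 4 and 5, $\tau$ is a sum of $n$-pieces of size $C_\delta$, plus a scalar multiple of $I$. By (2.2), $\omega_nW_n^{-\beta}\ge c\,\omega_*$. So Lemma 2 and (5.3) give (K1) and the first part of (K2), with $C_\delta$ in place of $M$.

The energy estimate for the heat equation gives
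$$\|\nabla\tilde u\|_{L^2_{t,x}}\le C\sup_t\|\tau\|_2+C\nu^{-1/2}\|u\cdot\nabla u\|_{L^2_{t,x}}\le C_\delta\omega_*.$$
These constants $C_\delta$ do not depend on $M$, and we take $M$ larger than them.

By (4.7) with $q=2$ and $q=8$,
$$\|\tilde u\|_\infty\le C\int_0^{2\nu}\min(r^{-1},r^{-5/8})\,dr+C\le C\log\nu\le\nu^{1/100}.$$

**Condition (K3).** By Lemma 2 and (5.3),
$$\tilde S_n=S_n^*-S_0^*+\sum_{j=1}^nr_j+O_\delta(\omega_n+\omega_*).$$
We have $\omega_n+\omega_*\le C\eta S_n^*$. By (4.6) and the first inequality in (2.4),
$$|\tilde S_n-S_n^*+S_0^*|\le(C\delta+C_\delta\eta)S_n^*.$$
Since $r_j$ has mean zero, $|\int_0^tr_j|\le C\delta\min(\int_0^t\omega_j,\int_t^1\omega_j)$. The second inequality in (2.4) then gives
$$\Big|\int_0^t(\tilde S_n-S_n^*)\Big|\le2\delta^2+C\delta+C_\delta\eta.$$
So (K3) holds when $\delta$ is a sufficiently small absolute constant.

**Compactness.** By (4.7) and (5.3), the fields $\tilde u$ are uniformly Hölder continuous in $x$. Their time derivatives are bounded in $L^2_tH^{-1}$, since $\nu$ is now fixed. So they are bounded and equicontinuous, and the image of the map is relatively compact in $\mathcal K$.

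**Continuity.** Let $u^k\to u$ in $\mathcal K$. By Lemma 1, backward trajectories from a compact subset of $\mathbb R^2\setminus\{0\}$ stay in another such set, uniformly in $k$. Hence the flows and their derivatives converge locally uniformly away from the origin.

For each $n$, the objects $S_n$, $h_n$, $\Sigma_n$ and $B_n$ therefore converge uniformly. The $\Sigma_n$ are supported away from $0$, and the $B_n$ are bounded in $C^\beta$. So $\mathcal R\Sigma_n(0)$, $\mathcal RB_n(0)$ and $\gamma_n$ converge as well.

Consequently $\tau[u^k]\rightharpoonup\tau[u]$ and $u^k\cdot\nabla u^k\rightharpoonup u\cdot\nabla u$ in $L^2_{t,x}$. By (5.1), $\tilde u^k\to\tilde u$ in distributions. By compactness, the convergence holds in $\mathcal K$.

The Schauder–Tychonoff theorem now gives a fixed point. ∎

## 6. Proofs of the theorems

Let $(u,\tau)$ be the solution given by Proposition 6. By (5.1) and (5.2), $u\in L^\infty_tL^2$ and $\|u(0)\|_2\le C\nu^{1/2}$. From now on, constants $c,C$ may depend on the parameters.

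### Regularity before time 1

Fix $t_1<1$ and put $\alpha=\eta/2$. In this subsection constants may also depend on $t_1$. On $[0,t_1]$ we have $cs_n\le\theta_n\le Cs_n$, so
$$\omega_n\le Ce^{-3\eta n/4},\qquad\sum_n\omega_nW_n^{-\alpha}\le C.$$

The proof of Lemma 2 and interpolation show that $\mathcal R$ maps each $n$-piece to a function with $C^\alpha$ norm at most $C\omega_nW_n^{-\alpha}$. Together with (5.3), this gives $u\in L^\infty(0,t_1;C^{1,\alpha})$.

The same argument applies to $\Delta^{-1}\operatorname{div}\operatorname{div}$. The scalar parts $\gamma_n\kappa\eta\rho_n/s_n$ are uniformly bounded and have disjoint supports. Hence the pressure
$$p=\Delta^{-1}\operatorname{div}\operatorname{div}(\nu\tau-u\otimes u)$$
is bounded on $[0,t_1]$.

In Case I, Step 3 of Lemma 5 and (4.2) give
$$\|H_n\|_\infty\le Cs_n^{3/2},\qquad[H_n]_\beta\le Cs_n^{3/2}5^{\beta n}.$$
So $\|H_n\|_{C^\alpha}\le Cs_n^{3/2}5^{\alpha n}$, which is summable. In Case II, similarly, $\|\tau_n\|_{C^\alpha}\le Cs_n^35^{\alpha n}$, and $B\in C^\alpha$ by Lemma 4. Thus $H$ in Case I, and $\tau$ in Case II, belong to $L^\infty(0,t_1;C^\alpha)$.

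### The initial data

The initial stress is compactly supported in all cases. In Cases II and III,
$$\tau_n(0)=\gamma_n\kappa\eta\,s_n^{-1}z_n(0)\,h_n(Y_0)\,e_1\otimes e_1,$$
and this function is of class $C^{1,\beta}$ by (4.2).

*Case II.* The conformation tensor is $\zeta I+\mu^{-1}\sum_n\tau_n(0)$. It is positive definite away from the origin and vanishes at the origin.

By (4.2), $\|\nabla\tau_n(0)\|_\infty\le C2^ns_n$ and $\|\tau_n(0)\|_{C^{1,\beta}}\le C5^n$. The support has area at most $C4^{-n}$ and lies in a fixed ball. So
$$\|\tau_n(0)\|_{H^1}\le Ce^{-\eta n},\qquad\|\tau_n(0)\|_{H^{1+\beta/2}}\le C5^n.$$
By interpolation, the series converges in $H^s$ for $s=1+\beta\eta/8$. By (5.2), $u(0)\in H^{s+1}$.

*Case III.* Here $B(0)=0$ and $\|\tau(0)\|_\infty\le C_\delta\eta$. Since $\mu$ does not depend on $\eta$, we can take $\eta$ so small that $\|\tau(0)/\mu\|_\infty\le\varepsilon_0$. This is the bound on $A_0-I$.

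The sum is locally finite away from the origin, so $\tau(0)$ is $C^1$ there. By (4.5),
$$\|\partial_2\tau_n(0)\|_q\le C2^{n(1-2/q)}e^{-\eta n/4},$$
which is summable for $q$ slightly larger than $2$.

### The blowup rate

The upper bound on $\nabla u$ is (2.7). By (2.8) and the continuity of $\nabla u(t)$,
$$\partial_1u_1(0,t)=\lim_{n\to\infty}S_n(t)\ge\frac{\kappa}{2(1-t)}.$$

By Lemma 5, $\|\tau_n\|_\infty\le C\theta_n/s_n\le C/(1-t)$, and the supports are disjoint. The proof of Lemma 4 shows that $|B|\le C$ in Case II and $|B|\le C/(1-t)$ in Case III. This gives the upper bound on $\tau$.

For the lower bound in Cases I and II, choose $n$ with $1-t\le s_n\le2(1-t)$, so that $\theta_n\ge\frac12$. At the point $\Xi_t(e_1)$ we have $h_n(Y)\ge1$, $|b|\ge c$ and, by symmetry, $\phi=0$. So $|\tau_n|\ge c/(1-t)$ at that point.

In Case III,
$$I+\tau/\mu\ge e^{-a}F_{0,t}\,\big(I+\tau(0)/\mu\big)(X_{t,0})\,F_{0,t}^T\ge cF_{0,t}F_{0,t}^T.$$
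By Lemma 1, $|F_{0,t}|^2\ge c/(s_n+1-t)$ on $\mathcal A_n(t)$. Letting $n\to\infty$ gives the lower bound. This proves (1.1).

### Uniqueness

Denote the constructed solution by $(\bar u,\bar\tau,\bar p)$. Let $(u,\tau,p)$ be any strong solution with the same data. We work on $[0,t_1]$, where $\bar u$, $\nabla\bar u$, $\bar\tau$ and $\bar p$ are bounded.

The map $Z=\bar X_{0,t}\circ X_{t,0}$ is bi-Lipschitz and preserves area. Put
$$\xi=Z-\mathrm{id},\qquad w=\bar u\circ Z-u,\qquad\sigma=\bar\tau\circ Z-\tau,\qquad D_t=\partial_t+u\cdot\nabla.$$
Then
$$D_t\nabla\xi=\nabla w-\nabla\xi\,\nabla u,\qquad(\nabla\bar u)\circ Z-\nabla u=\nabla w-((\nabla\bar u)\circ Z)\nabla\xi.$$
Subtracting the stress equations gives
$$|D_t\sigma|\le C(1+|\nabla u|)|\sigma|+C|\nabla w|+C|\nabla\xi|.$$
Since $\nabla u\in L^1_tL^\infty$, Gronwall's inequality gives

$$\ell(t):=\|\nabla\xi\|_2+\|\sigma\|_2\le C\int_0^t\|\nabla w\|_2.\tag{6.1}$$

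We use Piola's identity $(\operatorname{div}f)\circ Z=\operatorname{div}((f\circ Z)\operatorname{cof}\nabla Z)$. In two dimensions, $\operatorname{cof}\nabla Z=I+\operatorname{cof}\nabla\xi$. Applying the identity to the bounded field $f=\nu\nabla\bar u+\nu\bar\tau-\bar pI$ gives

$$\partial_tw+\operatorname{div}(w\otimes u)-\nu\Delta w+\nabla(\bar p\circ Z-p)=\operatorname{div}R,\qquad\|R\|_2\le C\ell.\tag{6.2}$$

Incompressibility gives
$$\operatorname{div}w=-\operatorname{div}\big((\operatorname{cof}\nabla\xi)^T\,\bar u\circ Z\big)=\operatorname{tr}\big(((\nabla\bar u)\circ Z)\nabla\xi\big).$$
Hence $\|w-\mathbb Pw\|_{H^1}\le C\ell$. With (6.1), this yields $\ell^2\le C\int_0^t\|\nabla\mathbb Pw\|_2^2$.

Testing (6.2) with $\mathbb Pw$ gives
$$\frac d{dt}\|\mathbb Pw\|_2^2+\nu\|\nabla\mathbb Pw\|_2^2\le C\|\mathbb Pw\|_2^2+C\int_0^t\|\nabla\mathbb Pw\|_2^2.$$
By Gronwall's inequality, $\mathbb Pw=0$ and $\ell=0$. So $w=0$. Since $D_t\xi=w$, also $Z=\mathrm{id}$, and the two solutions coincide.

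For MHD, apply this argument to $\tau=H\otimes H$. It gives $u=\bar u$, and the linear equation for $H$ then gives $H=\bar H$.

### Return to physical variables

Take $L=(\nu_0T/\nu)^{1/2}$. The conditions on $T$ in Theorems 2 and 3 imply the conditions on $a$ and $\mu$ in Cases II and III. Case I imposes no condition on $T$. In Cases I and II, $\eta$ is an absolute constant, and so are $\alpha$ and $s$.

It remains to prove the smallness statement in Theorem 1. The physical data satisfy
$$\|v_0\|_2+\|H_0\|_2\le C\nu_0\nu^{-1/2},$$
with $C$ independent of $\nu$ and $T$. Fix $\nu$ large enough to make this small, and then let $T\to\infty$. The amplitudes scale like $T^{-1/2}$ and the lengths like $T^{1/2}$, so the Hölder norms tend to zero. This completes the proofs of Theorems 1–3. ∎
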